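\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\RSS}{\mathrm{RSS}}

\begin{document}
\title{Additive Isotonic Regression with Many Covariates: Oracle Property, Noise Inflation and Interpolation Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Additive isotonic regression estimates the monotone effects of several covariates without a smoothing parameter. For a fixed number $d$ of covariates, least squares is known to estimate each component as well as if the others were given. We determine how long this oracle property persists when $d$ grows with the sample size $n$, and what replaces it. The covariates are independent, the errors are Gaussian with variance $\sigma^2$, all components are strictly increasing, and the estimator carries a boundary correction. We show that the oracle property holds for $d=o(n^{2/3})$ and that this order is sharp. For $d$ of order $n^{2/3}$, the components still have independent Chernoff limits, but $\sigma^2$ is replaced by the root $\tau^2$ of $\tau^2=\sigma^2+\kappa\tau^{4/3}$, where $\kappa$ is an explicit multiple of $d/n^{2/3}$. This description is valid up to $\kappa=(\sigma/2)^{2/3}$. At that point the effective variance has doubled and the mean squared residual vanishes. We also obtain the exact limiting error and consistent estimators of $\sigma^2$ and $\tau^2$.
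\end{abstract}

\noindent\textbf{Keywords:} Additive model, Cavity method, Chernoff distribution, Isotonic regression, Oracle property, Phase transition.

\section{Introduction}
Additive models are a standard way to carry out nonparametric regression with many covariates. When the direction of each effect is known, monotonicity can take the place of smoothing. The least squares fit is then computed by cycling the Pool-Adjacent-Violators algorithm over the covariates \cite{bac}. With one covariate, its pointwise error has order $n^{-1/3}$ and a Chernoff limit \cite{brunk}. Mammen and Yu \cite{my} proved that, for a fixed number of covariates, each fitted component is asymptotically equivalent to the oracle estimator that knows all the other components.

Several related results are available. For example, \cite{cheng} added a linear part to the model, and \cite{cs} proved consistency for generalized additive models under various shape constraints. On a full Cartesian product design the fit separates into univariate problems \cite{gs}, but such a design needs $n\ge2^d$. Risk bounds for a shape-restricted component in the presence of a second additive component were derived in \cite{hw}; they give rates rather than limit laws. For large $d$, attention has centered on sparse models and penalized estimators \cite{fm,gmw}. To our knowledge, it has remained open how many active components the oracle property tolerates, and no limit law is known beyond that range.

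A separate literature studies linear and generalized linear models whose complexity is proportional to $n$. There, estimating the other coefficients adds noise to each coefficient, and the added variance solves a fixed-point equation \cite{ek,sc}. For least squares under convex constraints, including monotonicity, such equations were established for Gaussian designs in \cite{han}. Universality results for design matrices with independent entries were given in \cite{hs}. These results do not apply to additive isotonic regression, whose design columns are the nested indicators $\one\{X_{ij}>x\}$.

In this paper we give the asymptotic theory of additive isotonic least squares from bounded $d$ up to interpolation. We make three contributions. (i) We prove the oracle property for all $d=o(n^{2/3})$, with no sparsity assumption. (ii) For $d\asymp n^{2/3}$ we show that the oracle property fails, find the limit laws that replace it, and locate the interpolation threshold exactly. (iii) We give consistent estimators of the true and the effective noise variance.

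Our assumptions on the design and the errors are stronger than those of \cite{my}, who allow dependent covariates and non-Gaussian errors for fixed $d$. The proofs borrow the leave-one-covariate-out and leave-one-observation-out strategy of \cite{ek}. They also follow the optimal value while components are added one at a time, as in the cavity method \cite{ass}. The new ingredient is Proposition \ref{p:resp}, a linear response formula for projection onto a general convex set. It is uniform over monotone perturbations and accurate on windows of length about $n^{-1/3}$, which makes pointwise limits accessible.

Section \ref{s:model} introduces the estimator and the effective noise level. Section \ref{s:main} states the main results, and Section \ref{s:red} reduces them to a problem with one covariate. Section \ref{s:sum} concludes. The proofs are given in the Appendix.

\section{Additive isotonic least squares}\label{s:model}
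\subsection{Model and estimator}
We observe
\[
Y_i=\mu+\sum_{j=1}^d f_j(X_{ij})+\eps_i,\qquad i=1,\dots,n,
\]
where $d\geq1$ and the $f_j$ may depend on $n$. The following conditions are in force throughout, with fixed $\sigma>0$ and $L\ge1$.
\begin{enumerate}
\item[(C1)] The $X_{ij}$ are independent and uniform on $[0,1]$.
\item[(C2)] The $\eps_i$ are independent $N(0,\sigma^2)$ and independent of the covariates.
\item[(C3)] Each $f_j$ belongs to the class $\mathcal F$ of functions with $\int_0^1f=0$ whose derivative is $L$-Lipschitz and takes values in $[1/L,L]$.
\end{enumerate}
Put $b=n^{-1/3}$. Let $\G$ be the cone of nondecreasing functions on $[0,1]$ that are constant on $[0,b]$ and on $[1-b,1]$. We extend them as constants beyond $0$ and $1$. The estimator is any measurable choice of
\begin{equation}\label{e:lse}
(\hat\mu,\hat f_1,\dots,\hat f_d)\in\mathop{\rm arg\,min}_{a\in\mathbb R,\ g_j\in\G}\ \sum_{i=1}^n\Big\{Y_i-a-\sum_{j=1}^dg_j(X_{ij})\Big\}^2,
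\end{equation}
normalized by $\sum_i\hat f_j(X_{ij})=0$. Write $\hat Y$ for the fitted vector and $\RSS=\|Y-\hat Y\|^2$.

\begin{remark}
Some boundary convention is unavoidable. If $d/\sqrt n\to\infty$, then with probability tending to one some observation is the smallest in one covariate and the largest in another. Without pooling at the ends, the first component could be lowered and the second raised at that observation by an arbitrary amount, leaving the fit unchanged. The proofs use only that the pooled intervals have lengths of order $n^{-1/3}$.
\end{remark}

\subsection{The effective noise level}
Let $W$ be a two-sided standard Brownian motion and let $V=\mathop{\rm arg\,max}_t\{W(t)-t^2\}$, which has Chernoff's distribution. Define
\[
c(f)=E(V^2)\int_0^1\{4f'(x)\}^{2/3}dx,\qquad
\kappa_n=n^{-2/3}\sum_{j=1}^dc(f_j),\qquad \kappa_c=(\sigma/2)^{2/3}.
\]
By (C3), $\kappa_n\asymp d/n^{2/3}$. The map $\tau\mapsto(\tau^2-\sigma^2)\tau^{-4/3}$ increases from $0$ to $\infty$ on $[\sigma,\infty)$. Hence for $\kappa\ge0$ the equation
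\begin{equation}\label{e:fix}
\tau^2=\sigma^2+\kappa\tau^{4/3}
\end{equation}
has a unique positive root $\tau(\kappa)$. Put
\[
\varrho(\kappa)=\{2\sigma^2-\tau(\kappa)^2\}/\tau(\kappa).
\]
Then $\tau(\kappa_c)^2=2\sigma^2$, and $\varrho$ decreases from $\sigma$ to $0$ on $[0,\kappa_c]$.

\section{Asymptotic behavior of the estimator}\label{s:main}
\subsection{The oracle property}
Let $\hat f_j^{\rm or}$ be the ordinary isotonic regression of $f_j(X_{ij})+\eps_i$ on $X_{ij}$.

\begin{theorem}\label{t:or}
If $d=o(n^{2/3})$, then for every $x\in(0,1)$ and every $j=j_n\le d$,
\[
\hat f_j(x)-\hat f_j^{\rm or}(x)=o_p(n^{-1/3}).
\]
\end{theorem}

The other components may have errors whose absolute values add up to nearly $n^{1/3}$. Theorem \ref{t:or} says that they have no first-order effect on an error of size $n^{-1/3}$.

\subsection{Noise inflation and interpolation}
\begin{theorem}\label{t:main}
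Suppose $\kappa_n\to\kappa\in[0,\kappa_c)$, and let $\tau=\tau(\kappa)$.
\begin{enumerate}
\item[(a)] For fixed $p$, distinct indices $j_1,\dots,j_p$ and fixed $x_1,\dots,x_p\in(0,1)$, the variables
\[
\frac{n^{1/3}\{\hat f_{j_l}(x_l)-f_{j_l}(x_l)\}}{\{4\tau^2f_{j_l}'(x_l)\}^{1/3}},\qquad l=1,\dots,p,
\]
converge jointly in distribution to independent copies of $V$.
\item[(b)] For every $a>0$, $\max_{j\le d}\|\hat f_j-f_j\|_\infty=o_p(n^{-1/3+a})$.
\item[(c)] We have
\[
\frac1{\kappa_n}\sum_{j=1}^d\int_0^1(\hat f_j-f_j)^2\to^p\tau^{4/3},\qquad
\frac{\|\hat Y-E(Y\mid X)\|^2}n\to^p\tau^2-\sigma^2,\qquad
\frac{\RSS}n\to^p\varrho(\kappa)^2.
\]
\end{enumerate}
\end{theorem}

For $\kappa>0$ the limit in (a) is wider than that of the oracle by the factor $(\tau/\sigma)^{2/3}$. Thus the order in Theorem \ref{t:or} cannot be improved. The next result, together with (c), identifies $\kappa_c$ as the threshold for asymptotic interpolation.

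\begin{theorem}\label{t:int}
If $\liminf\kappa_n\ge\kappa_c$ and $d=o(n)$, then $\RSS/n\to^p0$.
\end{theorem}

\begin{example}
Let $f_j(x)=x-1/2$ and $\sigma=1$. Since $E(V^2)\approx0.2636$ \cite{gw}, the threshold is $d\approx0.95\,n^{2/3}$. At about $61\%$ of this value, $\tau^2=3/2$ while $\RSS/n$ tends to $1/6$. The mean squared residual then understates the variance needed for inference by a factor of nine.
\end{example}

\subsection{Estimating the two variances}
The vector $\hat Y$ is the projection of $Y$ onto a polyhedral cone. Let $\mathrm{df}$ be the dimension of the smallest face that contains it.

\begin{corollary}\label{c:var}
Under the assumptions of Theorem \ref{t:main}, $\mathrm{df}/n\to^p2(1-\sigma^2/\tau^2)$, and
\[
\hat\tau^2:=\frac{\RSS/n}{(1-\mathrm{df}/n)^2}\to^p\tau^2,\qquad
\hat\sigma^2:=\hat\tau^2\Big(1-\frac{\mathrm{df}}{2n}\Big)\to^p\sigma^2.
\]
\end{corollary}

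\begin{remark}
The statistic $\hat\tau^2$ has the form of generalized cross-validation. To first order in $\mathrm{df}/n$, $\hat\sigma^2$ equals $\RSS/(n-1.5\,\mathrm{df})$, the correction that Meyer and Woodroofe \cite{mw} proposed for one covariate.
\end{remark}

\section{Reduction to one covariate}\label{s:red}
From now on $d=O(n^{2/3})$, except in the proof of Theorem \ref{t:int}. An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(n^{-D})$ for every $D$. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le n^aB$ w.o.p.\ for every $a>0$. All such bounds, and the constants $C$, are uniform over $\mathcal F$ and over the indices and sets involved. A statement holds ``on'' an event if it holds w.o.p.\ whenever that event occurs. We fix the scales
\[
\ell=n^{-0.34}\ll b\ll\delta=n^{-0.33}.
\]

\subsection{Linear response of a convex projection}
Let $U=(U_1,\dots,U_n)$ be one column of the design and let $f\in\mathcal F$. Write $h(U)=(h(U_i))_{i\le n}$, and put
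\[
\mathcal H=\{h=g-f:\ g\text{ nondecreasing},\ \|h\|_\infty\le\delta\},\qquad
\|x\|_*=\max_{|I|\le\delta}\Big|\sum_{U_i\in I}x_i\Big|,
\]
where $I$ ranges over subintervals of $[0,1]$.

\begin{proposition}\label{p:resp}
Let $K\subset\mathbb R^n$ be a nonrandom closed convex set with $K+\mathbb R\one=K$ and $\mathrm{dist}(0,K)\le\sqrt n$. Let $r(y)=y-\Pi_Ky$ be the projection residual and $\gamma=\ip{r(\eps)}{\eps}/(n\sigma^2)$. For $v=h(U)$ with mean $\bar v$, define $e(h)$ by
\[
r(\eps-v)=r(\eps)-\gamma(v-\bar v\one)+e(h).
\]
Then $\sup_{h\in\mathcal H}\|e(h)\|_*\prec n^{0.31}$.
\end{proposition}

Sums of the noise over the windows that determine an isotonic fit have size $n^{1/3}$. The remainder $e(h)$ is of smaller order.

\subsection{Adding one component}
For $J\subset[d]=\{1,\dots,d\}$, consider the problem in which the components outside $J$ are known. We impose an auxiliary bound on the oscillation, to be removed later:
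\[
K_J=\Big\{a\one+\sum_{j\in J}(g_j-f_j)(X_{\cdot j}):\ a\in\mathbb R,\ g_j\in\G,\ g_j(1)-g_j(0)\le2L\Big\}.
\]
This is a polyhedron. Set
\[
r^J=\eps-\Pi_{K_J}\eps,\qquad \rho_J=\frac{\|r^J\|}{\sqrt n},\qquad
\gamma_J=\frac{\ip{r^J}{\eps}}{n\sigma^2},\qquad \tau_J=\frac{\rho_J}{\gamma_J}.
\]
A \emph{$J$-solution} is a family $(g_j)_{j\in J}$ representing the projection, normalized so that each $v_j=(g_j-f_j)(X_{\cdot j})$ sums to zero. Thus
\begin{equation}\label{e:res}
r^J=\eps-\bar\eps\one-\sum_{j\in J}v_j.
\end{equation}
For a vector $\xi$, let $\tilde g$ be a least squares fit in $\G$ to the univariate data $f(U)+\xi$, and put
\begin{equation}\label{e:uni}
\tilde v=(\tilde g-f)(U),\qquad \tilde G=\ip{\xi}{\tilde v}-\|\tilde v\|^2/2.
\end{equation}

\begin{proposition}\label{p:one}
Fix $\rho_*>0$. Let $j\in J$ and $J'=J\setminus\{j\}$. In \eqref{e:uni} take $f=f_j$, $U=X_{\cdot j}$ and $\xi=r^{J'}/\gamma_{J'}$. On $\{\rho_{J'}\ge\rho_*\}$, the numbers $\rho_{J'},\gamma_{J'},\tau_{J'}$ lie in $[1/C,C]$, and all $J$-solutions satisfy
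\begin{gather}
\tilde g(x-\ell)-\ell\le g_j(x)\le\tilde g(x+\ell)+\ell\quad(0\le x\le1),\qquad \|g_j-f_j\|_\infty\prec n^{-1/3},\label{e:sand}\\
\|v_j\|^2=\|\tilde v\|^2+O_\prec(n^{0.33}),\qquad
\|r^{J'}\|^2-\|r^J\|^2=2\gamma_{J'}\tilde G+O_\prec(n^{0.33}),\label{e:gain}\\
\ip{r^J}{v_j}=\gamma_{J'}(\tilde G-\|\tilde v\|^2/2)+O_\prec(n^{0.33}).\label{e:cross}
\end{gather}
\end{proposition}

The vector $\xi$ is independent of $X_{\cdot j}$ and has mean square $\tau_{J'}^2$. So the $j$th component behaves like a univariate fit at noise level $\tau_{J'}$.

\subsection{Identifying the noise level}
Summing \eqref{e:cross} over $j$ gives an algebraic relation between $\rho_J$ and $\tau_J$. The second part of \eqref{e:gain} gives a differential equation for $\rho_J$ as components are added. Together they determine both quantities.

\begin{proposition}\label{p:ode}
If $\kappa_n\to\kappa\in[0,\kappa_c)$, then $\rho_{[d]}\to^p\varrho(\kappa)$ and $\tau_{[d]}\to^p\tau(\kappa)$.
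\end{proposition}

\section{Summary and discussions}\label{s:sum}
We have shown that the single number $\kappa_n$ governs the interaction between the components of an additive isotonic fit. The oracle property holds when $\kappa_n\to0$. A limit in $(0,\kappa_c)$ inflates the noise variance by a factor between one and two, which can be estimated from the data. From $\kappa_c$ onward the mean squared residual vanishes.

Several questions remain. We do not describe the individual components at or beyond $\kappa_c$. Independence of the covariates enters through Proposition \ref{p:resp}, and dependence may change equation \eqref{e:fix}. We expect the results to hold for other light-tailed errors, but our identification of $\gamma$ uses Gaussianity.

\appendix
\section{Appendix}
\subsection{Preliminaries}
Cut $[0,1]$ into $N=\lceil n^{\log n}\rceil$ equal cells. W.o.p.\ no cell contains two of the $U_i$. Then every interval contains the same design points as a union of consecutive cells whose endpoints are within $1/N$ of its own. Bernstein's inequality and a union bound give, for any vector $x$ independent of $U$ and simultaneously for all intervals $I$,
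\begin{equation}\label{a:bern}
\sum_ix_i\big(\one\{U_i\in I\}-|I|\big)\prec\|x\|\,|I|^{1/2}+\|x\|_\infty .
\end{equation}
In particular the spacings are $O_\prec(1/n)$, and w.o.p.\ every interval with $|I|\ge\ell/4$ contains between $n|I|/2$ and $2n|I|$ points.

On an interval of length at most $\delta$, each $h\in\mathcal H$ has supremum norm and total variation at most $C\delta$. Summation by parts on $\lceil1/\delta\rceil$ such intervals gives
\begin{equation}\label{a:abel}
|\ip{x}{h(U)}|\le C\|x\|_*\qquad(x\in\mathbb R^n).
\end{equation}
The same argument, with \eqref{a:bern} for $x=\one$, gives uniformly in $h\in\mathcal H$ and $|I|\le\delta$
\begin{equation}\label{a:emp}
\sum_{U_i\in I}h(U_i)-n\int_Ih\prec n^{0.005},\quad
\overline{h(U)}-\int h\prec n^{-0.665},\quad
\frac{\|h(U)\|^2}n-\int h^2\prec n^{-0.995}.
\end{equation}
These bounds are unaffected if $\delta$ is multiplied by a constant.

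\begin{lemma}\label{l:cmp}
Let $\ell\le u\le b$. W.o.p.\ the following holds for all $y,y^\circ\in\mathbb R^n$ with least squares fits $g,g^\circ\in\G$. If the average of $y-y^\circ$ over every interval of length at least $u/2$ is at most $\theta$ in absolute value, then
\[
g^\circ(x-u)-\theta\le g(x)\le g^\circ(x+u)+\theta\qquad(0\le x\le1).
\]
\end{lemma}
\begin{proof}
By the min-max formula \cite{rwd}, $g(U_i)=\min_{t\ge U_i}\max_{s\le U_i}\mathrm{Av}_y[s,t]$, where $\mathrm{Av}_y$ denotes the average and $[s,t]$ does not split a pooled interval. Suppose $x+u\le1$, and let $U_i$ and $U_k$ be the first and last design points in $[x,x+u]$. Then $U_k-U_i\ge u/2$, so
\[
g(x)\le g(U_i)\le\min_{t\ge U_k}\max_{s\le U_i}\mathrm{Av}_y[s,t]\le g^\circ(U_k)+\theta\le g^\circ(x+u)+\theta .
\]
If $x+u>1$, use $g(1)=\max_s\mathrm{Av}_y[s,1]$, in which every interval has length at least $b$. The lower bound is symmetric.
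\end{proof}

Take $u=b$ and $y^\circ=f(U)$, whose fit is within $Cb$ of $f$. By \eqref{a:bern}, for $\xi$ independent of $U$,
\begin{equation}\label{a:sup}
\sum_i\xi_i=0,\quad\|\xi\|\prec\sqrt n,\quad\|\xi\|_\infty\prec n^{1/3}
\quad\Longrightarrow\quad\|\tilde g-f\|_\infty\prec n^{-1/3}.
\end{equation}

\subsection{Proof of Proposition \ref{p:resp}}
The map $r$ is $1$-Lipschitz, its coordinates sum to zero, and $r(y+a\one)=r(y)$. Also $\|r(y)\|\le\|y\|+\sqrt n$, so $\gamma\prec1$. Put
\[
s=n^{-0.3},\qquad\eta=n^{-0.53},\qquad m=\lceil n^{0.53}\rceil .
\]
Let $Z\sim N(0,I_n)$ be independent of $(\eps,U)$. W.o.p.\ both $\|\eps\|_\infty$ and $\|Z\|_\infty$ are at most $\log n$. We will compare $r(\eps-v)$ and $r(\eps)$ with $r(\eps+sZ)$. Since $s\gg\delta$, the added noise hides $v$, and conditioning on both arguments of $r$ leaves $U$ almost uniform.

\emph{Step 1: a net.} Let $\mathcal N$ consist of $0$ and of all $g-f$ with $\|g-f\|_\infty\le2\delta$, where $g$ is nondecreasing, constant on cells and $\eta\mathbb Z$-valued. There are at most $C/\eta$ possible levels, so $\log|\mathcal N|\le Cm\log^2n$. Given $g-f\in\mathcal H$, evaluate $g$ at one point of each cell, using the design point if there is one, and round down. This gives an element of $\mathcal N$ and changes each $v_i$ by at most $\eta$. By Cauchy--Schwarz, $\|e(h)\|_*$ changes by $O_\prec(\sqrt{n\delta}\,\sqrt n\,\eta)=O_\prec(n^{0.305})$.

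It therefore suffices to treat $h\in\mathcal N$. Subtracting a constant does not change $e(h)$, so we assume $\int h=0$ and $\|h\|_\infty\le4\delta$.

\emph{Step 2: the response is spread over many coordinates.} Let $|x|_m$ be the sum of the $m$ largest $|x_i|$. It is the maximum of $\ip wx$ over the at most $(2n)^m$ vectors $w\in\{0,\pm1\}^n$ with $m$ nonzero entries. Fix $h$ and $w$. For each $t$, the vector $y=\eps-tv$ has a density. By the theorems of Rademacher and Fubini, almost surely
\[
\ip{w}{r(\eps)-r(\eps-v)}=\int_0^1\ip{\nabla r(\eps-tv)^\top w}{v}\,dt .
\]
Given $y$, the $U_i$ are independent with densities proportional to $\exp[-\{y_i+th(u)\}^2/(2\sigma^2)]$. If $\|y\|_\infty\le2\log n$, these densities are $1+O(\delta\log n)$, so $|E(v_i\mid y)|\le C\delta^2\log n$. The vector $\nabla r(y)^\top w$ is a function of $y$ with norm at most $\sqrt m$. By Hoeffding's inequality, the event that $\|y\|_\infty\le2\log n$ and the integrand exceeds
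\[
C\sqrt{nm}\,\delta^2\log n+C\delta m\log^{3/2}n
\]
has probability at most $e^{-m\log^3n}$. The integrand is bounded by $n$. Hence the integral over $t$ of its excess on these events is larger than $1$ with probability at most $ne^{-m\log^3n}$. A union bound over $h$ and $w$ gives
\[
\max_{h\in\mathcal N}|r(\eps)-r(\eps-v)|_m\prec\sqrt{nm}\,\delta^2+\delta m\le Cn^{0.2}.
\]
The same argument applies with $-sZ$ in place of $v$. Indeed, given $y=\eps+tsZ$, the vector $Z$ is Gaussian with mean $tsy/(\sigma^2+t^2s^2)$ and covariance at most $I_n$. The resulting bound is $\sqrt{nm}\,s^2+sm\le Cn^{0.23}$. Thus $D(h)=r(\eps+sZ)-r(\eps-v)$ satisfies, uniformly over $\mathcal N$,
\begin{equation}\label{a:D}
|D(h)|_m\prec n^{0.23},\qquad\|D(h)\|\prec s\sqrt n .
\end{equation}

\emph{Step 3: conditioning.} Fix $h$ and condition on $y=\eps-v$ and $z=Z+v/s$. Then $D=D(h)=r(y+sz)-r(y)$ is fixed. The $U_i$ are conditionally independent, with densities
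\[
p_i(u)\propto\exp\Big[-\frac{\{y_i+h(u)\}^2}{2\sigma^2}-\frac{\{z_i-h(u)/s\}^2}2\Big].
\]
W.o.p.\ $\|y\|_\infty$ and $\|z\|_\infty$ are at most $2\log n$ for all $h$ at once. In that case, since $\int h=0$ and $\delta\le(\delta/s)^2$,
\[
p_i(u)=1+z_ih(u)/s+O\{(\delta/s)^2\log^2n\}.
\]
Let $I$ be a union of consecutive cells with $|I|\le2\delta$. Using $\sum_iD_i=0$ and $\|D\|_1\prec ns$, we obtain
\[
E\Big(\sum_{U_i\in I}D_i\,\Big|\,y,z\Big)=\frac{\ip Dz}s\int_Ih+O_\prec(n\delta^3/s),\qquad n\delta^3/s=n^{0.31}.
\]
Define $\hat\gamma=\ip{D(0)}{Z}/(ns)$. As $\|D-D(0)\|\le\|v\|$ and $\|z-Z\|=\|v\|/s$, we have $\ip Dz/s=n\hat\gamma+O_\prec(n\delta/s)$. So the conditional mean is $n\hat\gamma\int_Ih+O_\prec(n^{0.31})$.

We next bound the centered sum. The $m$ largest coordinates of $D$ contribute at most $|D|_m$. The others are bounded by $|D|_m/m$ and have total conditional variance at most $4\delta\|D\|^2$. By Bernstein's inequality, outside conditional probability $2e^{-m\log^3n}$ the centered sum is at most
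\[
C\big(\sqrt{\delta m}\,\|D\|+|D|_m\big)\log^3n
\]
in absolute value. This is $O_\prec(n^{0.3})$ by \eqref{a:D}. Take a union bound over $h$ and $I$, and subtract the result for $h=0$. Uniformly in $h\in\mathcal N$ and $|I|\le\delta$,
\begin{equation}\label{a:lin}
\sum_{U_i\in I}\{r(\eps)-r(\eps-v)\}_i=n\hat\gamma\int_Ih+O_\prec(n^{0.31}).
\end{equation}

\emph{Step 4: identifying $\hat\gamma$.} We use the Maurey--Pisier inequality \cite{pis}: a locally Lipschitz function $A$ of a standard Gaussian vector satisfies $E|A-EA|^q\le C_qE\|\nabla A\|^q$ for $q\ge1$. The gradients of $\ip{D(0)}Z$ and $\ip{r(\eps)}\eps$ are bounded by $C(\|Z\|+\|\eps\|+\sqrt n)$. Hence $\hat\gamma-E\hat\gamma\prec n^{-0.2}$ and $\gamma-E\gamma\prec n^{-1/2}$.

Let $\lambda=(1+s^2/\sigma^2)^{1/2}$, so that $\eps+sZ$ has the law of $\lambda\eps$. Regressing $Z$ on $\eps+sZ$ gives
\[
E\hat\gamma=\frac{E\ip{r(\lambda\eps)}{\lambda\eps}}{n(\sigma^2+s^2)}=E\gamma+O(s^2).
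\]
So $\hat\gamma-\gamma\prec n^{-0.2}$. Since $n|\int_Ih|\le Cn^{0.34}$, we may replace $\hat\gamma$ by $\gamma$ in \eqref{a:lin}. By \eqref{a:emp} we may replace $n\int_Ih$ by $\sum_{U_i\in I}(v_i-\bar v)$. \qed

\subsection{Residual bounds and proof of Proposition \ref{p:one}}
Let $\beta_j(x)=f_j(b\vee x\wedge(1-b))-f_j(x)$, so that $f_j+\beta_j\in\G$. We have $|\beta_j|\le Lb$ and $\int\beta_j^2\le2L^2b^3$. It follows that
\begin{equation}\label{a:mono}
\rho_J\le\rho_{J\setminus\{j\}}+Lb .
\end{equation}
The vector $k_J=\sum_{j\in J}\{\beta_j(X_{\cdot j})-\one\int\beta_j\}$ belongs to $K_J$. By Bernstein's inequality its entries are $O_\prec(n^{-1/6})$, so $\|k_J\|\prec n^{1/3}$. The properties of projections give $\|r^J\|\le\|\eps\|+\|k_J\|$ and $\ip{r^J}\eps\ge\|r^J\|^2-\|r^J\|\|k_J\|$. Therefore
\begin{equation}\label{a:comp}
\rho_J,\ \gamma_J,\ \tau_J\in[1/C,C]\qquad\text{on }\{\rho_J\ge\rho_*\}.
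\end{equation}

\begin{lemma}\label{l:crude}
For every $J$, $\|r^J\|_\infty\prec n^{1/3}$.
\end{lemma}
\begin{proof}
Delete observation $i$, and choose a $J$-solution measurably from the remaining data. Let $h_j$ be its error functions, which have mean zero over those data, and let $S$ be its residual sum of squares. Its residual at the deleted observation is
\[
R_i=\eps_i-\bar\eps_{-i}-\sum_{j\in J}h_j(X_{ij}).
\]
Optimality in the two problems gives $S+(r_i^J)^2\le\|r^J\|^2\le S+R_i^2$. Apply Hoeffding's inequality given the remaining data:
\begin{equation}\label{a:loo}
|r_i^J|\le|R_i|\prec1+\Big(\sum_j\|h_j\|_\infty^2\Big)^{1/2}+\sum_j\Big|\int h_j\Big| .
\end{equation}
Each $h_j$ has total variation at most $3L$. Hence $\|h_j\|_\infty\le3L$, and $\int h_j\prec n^{-1/2}$ by \eqref{a:bern}. Since $d=O(n^{2/3})$, we get $R_i\prec n^{1/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:one}]
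The first assertion is \eqref{a:comp}. Condition on the columns in $J'$ and apply Proposition \ref{p:resp} with $K=K_{J'}$, so that $\gamma=\gamma_{J'}$ and $r(\eps)=\gamma\xi$. By Lemma \ref{l:crude} and \eqref{a:sup}, $\|\tilde g-f\|_\infty\prec n^{-1/3}$.

Let $P$ be the projection onto $\G(U)=\{g(U):g\in\G\}$; it preserves sums. The function $F(y)=\|r(y)\|^2/2$ is convex with gradient $r$. Thus $v$ minimizes $F(\eps-v)$ over $\G(U)-f(U)$ if and only if it is a fixed point of
\[
\Psi(v)=P\{f(U)+v+r(\eps-v)/\gamma\}-f(U).
\]
Consider the compact convex set
\[
\mathcal B=\Big\{v\in\G(U)-f(U):\ \sum_iv_i=0,\ \|v\|_\infty\le\delta/2\Big\}.
\]
W.o.p.\ it contains $\tilde v$, and each $v\in\mathcal B$ equals $h(U)$ for some $h\in\mathcal H$. For such $v$,
\[
\Psi(v)=P\{f(U)+\xi+e(h)/\gamma\}-f(U).
\]
The average of $e(h)/\gamma$ over an interval with $|I|\ge\ell/2$ is
\[
O_\prec\Big\{\frac{n^{0.31}(1+|I|/\delta)}{n|I|}\Big\}=O_\prec(n^{-0.35}),
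\]
and so is at most $\ell$ w.o.p., uniformly in $h$. By Lemma \ref{l:cmp}, every $g\in\G$ with $g(U)=f(U)+\Psi(v)$ satisfies \eqref{e:sand}. In particular $\Psi$ maps $\mathcal B$ into $\mathcal B\cap\{\|v\|_\infty\le\delta/4\}$.

By Brouwer's theorem $\mathcal B$ contains a minimizer. Every minimizer in $\mathcal B$ has $\|v\|_\infty\le\delta/4$, and the minimizers with sum zero form a convex set. Hence they all lie in $\mathcal B$. They satisfy the oscillation bound, so imposing it on component $j$ does not change the set of minimizers. The vector $v_j$ of any $J$-solution is therefore a fixed point in $\mathcal B$, and $r^J=r(\eps-v_j)$. This proves \eqref{e:sand}.

Put $q(v)=\ip\xi v-\|v\|^2/2$. The class $\mathcal H$ is convex and contains $0$. Proposition \ref{p:resp} and \eqref{a:abel} thus give, uniformly in $v\in\mathcal B$ and $t\in[0,1]$,
\begin{equation}\label{a:dir}
\ip{r(\eps-tv)}v=\gamma\big(\ip\xi v-t\|v\|^2\big)+O_\prec(n^{0.31}).
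\end{equation}
Integrating over $t$ yields $F(\eps)-F(\eps-v)=\gamma q(v)+O_\prec(n^{0.31})$. On $\mathcal B$, the left side is maximized by $v_j$ and $q$ is maximized by $\tilde v$. This proves the second part of \eqref{e:gain}. By strong concavity it also gives
\[
\|v_j-\tilde v\|^2/2\le\tilde G-q(v_j)\prec n^{0.31}.
\]
As $\|\tilde v\|\prec n^{1/6}$ and $1/6+0.155<0.33$, the first part of \eqref{e:gain} follows. Finally, \eqref{a:dir} at $t=1$ gives \eqref{e:cross}.
\end{proof}

\begin{lemma}\label{l:fine}
On $\{\rho_J\ge\rho_*\}$, $\|r^J\|_\infty\prec n^{0.01}$.
\end{lemma}
\begin{proof}
In the proof of Lemma \ref{l:crude} we now have $S\ge\|r^J\|^2-R_i^2\ge n\rho_*^2/2$ w.o.p. Apply \eqref{a:mono} and Proposition \ref{p:one} to the remaining $n-1$ observations, which is allowed because only $b\asymp n^{-1/3}$ was used. This gives $\|h_j\|_\infty\prec n^{-1/3}$ for all $j\in J$. By \eqref{a:emp}, $\int h_j\prec n^{-0.665}$. Insert both bounds in \eqref{a:loo}.
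\end{proof}

\subsection{The univariate problem}
The next lemma adapts the inverse-process argument of Groeneboom \cite{gro85} to a fixed noise vector.

\begin{lemma}\label{l:uni}
Let $f=f_n\in\mathcal F$. Let $\xi$ be nonrandom with $\sum_i\xi_i=0$, $\|\xi\|_\infty\le n^{1/4}$ and $\|\xi\|^2/n\to\tau^2\in(0,\infty)$. Fix $x\in(0,1)$.
\begin{enumerate}
\item[(a)] $n^{1/3}\{\tilde g(x)-f(x)\}/\{4\tau^2f'(x)\}^{1/3}\to^dV$, and $\tilde g(x+\ell)-\tilde g(x-\ell)=o_p(n^{-1/3})$.
\item[(b)] Let $\xi^\circ$ satisfy the same conditions, with $\|\xi-\xi^\circ\|^2=o(n)$. Let $g^\circ$ be the corresponding fit, with or without pooling. Then $\tilde g(x)-g^\circ(x)=o_p(n^{-1/3})$.
\item[(c)] Both $n^{-1/3}\|\tilde v\|^2-c(f)\tau^{4/3}$ and $n^{-1/3}\tilde G-\frac32c(f)\tau^{4/3}$ tend to zero in $L^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Passing to subsequences, assume that $f_n'$ converges uniformly; in limits, $f'$ denotes this limit. For $x\in[b,1-b]$ and $x+tn^{-1/3}\in[0,1]$, let $I_i(t)=\one\{U_i\le x+tn^{-1/3}\}-\one\{U_i\le x\}$ and
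\[
N_x(t)=n^{-1/3}\sum_i\xi_iI_i(t),\qquad
Q_x(t)=n^{-1/3}\sum_i\{f(U_i)-f(x)\}I_i(t),\qquad S_x=N_x+Q_x .
\]
By the level-set characterization of isotonic regression \cite{rwd},
\begin{equation}\label{a:sw}
\{i:\tilde g(U_i)\le f(x)\}=\{i:U_i\le x+T_xn^{-1/3}\},
\end{equation}
where $T_x$ minimizes $S_x$ subject to $x+tn^{-1/3}\in\{0\}\cup[b,1-b]\cup\{1\}$.

We have $EN_x=0$ and $t^2/(2L)\le EQ_x(t)\le Lt^2/2$. Symmetrization and the inequalities of L\'evy and Rosenthal give, for $u\ge1$ and $q\ge2$,
\[
E\sup_{|t|\le u}\big(|N_x(t)|+|Q_x(t)-EQ_x(t)|\big)^q\le C_qu^{q/2}.
\]
Since $S_x(T_x)\le0$, summing over dyadic shells gives $P(|T_x|>u)\le C_qu^{-3q/2}$. Thus all moments of $T_x$, $Q_x(T_x)$ and $S_x(T_x)$ are bounded uniformly in $n$ and $x$.

The summands of $N_x$ are at most $n^{-1/12}$, and intervals form a VC class. By the functional Lindeberg theorem \cite[Section 2.11]{vw}, $(N_x,Q_x)$ converges weakly on compact sets to $(\tau W(t),f'(x)t^2/2)$. This also holds along $x_n\to x\in(0,1)$, and jointly at two distinct points with independent Brownian motions. Put $M=\max_t\{W(t)-t^2\}$ and $\omega(x)=\frac12(2\tau)^{4/3}f'(x)^{-1/3}$. The argmax theorem \cite[Theorem 3.2.2]{vw} and Brownian scaling give
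\begin{equation}\label{a:lim}
\big(T_x,\ Q_x(T_x),\ -S_x(T_x)\big)\to^d\big(\{2\tau/f'(x)\}^{2/3}V,\ \omega(x)V^2,\ \omega(x)M\big),
\end{equation}
with independent limits at distinct points.

Let $x'=x+un^{-1/3}$. By \eqref{a:sw}, the events $\{\tilde g(x)\le f(x')\}$ and $\{T_{x'}\ge-u\}$ differ with probability $o(1)$. Since $V$ is symmetric and continuously distributed, the limit in (a) follows. The variables $n^{1/3}\{\tilde g(x\pm\ell)-f(x)\}$ are ordered and, by the same argument, have the same limit law. Hence their difference tends to zero in probability.

In (b), the two processes $S_{x'}$ converge jointly to the same limit, and so do their minimizers. Thus for each $u$ the events $\{\tilde g(x)\le f(x')\}$ and $\{g^\circ(x)\le f(x')\}$ differ with probability $o(1)$. With tightness this proves (b).

For (c), put $A_i(a)=\one\{\tilde g(U_i)>a\}-\one\{f(U_i)>a\}$. Then $\tilde v_i=\int A_i(a)\,da$ and $\tilde v_i^2/2=\int\{a-f(U_i)\}A_i(a)\,da$. Substituting $a=f(x)$ and using \eqref{a:sw},
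\begin{align*}
\|\tilde v\|^2/2&=n^{1/3}\int_b^{1-b}Q_x(T_x)f'(x)\,dx+O_\prec(1),\\
\tilde G&=-n^{1/3}\int_b^{1-b}S_x(T_x)f'(x)\,dx+O_\prec(1).
\end{align*}
The remainders come from levels outside $[f(b),f(1-b)]$. By \eqref{a:sup} and \eqref{a:bern}, the contributing levels have measure $O_\prec(n^{-1/3})$ and the integrands there are $O_\prec(n^{1/3})$. The remainders are also bounded by a power of $n$, so they are $o(n^{1/3})$ in $L^1$.

By \eqref{a:lim} and the moment bounds, the variances of the two integrals tend to zero. Their means tend to $E(V^2)\int\omega f'=c(f)\tau^{4/3}/2$ and $E(M)\int\omega f'$. It remains to use the known identity $EM=3E(V^2)$; see \cite{jan}. It follows by differentiating the scaling relation $E\max_t\{W(t)-\lambda t^2\}=\lambda^{-1/3}EM$ at $\lambda=1$.
\end{proof}

\subsection{Proof of Proposition \ref{p:ode}}
Write $o_1(1)$ for variables that are bounded in absolute value, w.o.p.\ on the event under discussion, by variables whose expectations tend to zero uniformly. An average of polynomially many such variables is again $o_1(1)$.

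By a subsequence argument, Lemma \ref{l:uni}(c) holds with $\tau^2=\|\xi\|^2/n$, uniformly when this lies in a compact subset of $(0,\infty)$. In the setting of Proposition \ref{p:one}, apply it given $\eps$ and the columns in $J'$. Lemma \ref{l:fine} and \eqref{a:comp} supply its hypotheses. On $\{\rho_{J'}\ge\rho_*\}$ we obtain
\begin{equation}\label{a:mean}
n^{-1/3}\|\tilde v\|^2=c(f_j)\tau_{J'}^{4/3}+o_1(1),\qquad
n^{-1/3}\tilde G=\tfrac32c(f_j)\tau_{J'}^{4/3}+o_1(1).
\end{equation}
On the same event, $\|r^J-r^{J'}\|\le\|v_j\|\prec n^{1/6}$, and so
\begin{equation}\label{a:stab}
|\rho_J-\rho_{J'}|+|\gamma_J-\gamma_{J'}|+|\tau_J-\tau_{J'}|\prec n^{-1/3}.
\end{equation}

Use the subscript $k$ for $J=[k]$, and let $t_k=n^{-2/3}\sum_{j\le k}c(f_j)$. By \eqref{e:res},
\[
n\rho_k^2=n\sigma^2\gamma_k-\sum_{j\le k}\ip{r^{[k]}}{v_j}.
\]
On $\{\rho_k\ge\rho_*\}$, \eqref{a:mono} allows us to apply \eqref{e:cross}, \eqref{a:mean} and \eqref{a:stab} to every $j\le k$, with $\rho_*/2$ in place of $\rho_*$. Each term of the sum equals $n^{1/3}\{\gamma_kc(f_j)\tau_k^{4/3}+o_1(1)\}$. Dividing by $n\rho_k$ gives
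\begin{equation}\label{a:alg}
\rho_k=\sigma^2/\tau_k-t_k\tau_k^{1/3}+o_1(1).
\end{equation}
On the same event and for $k<d$, \eqref{e:gain}, \eqref{a:mean} and \eqref{a:stab} with $J'=[k]$ give
\begin{equation}\label{a:step}
\rho_{k+1}-\rho_k=-(t_{k+1}-t_k)\big\{\tfrac32\tau_k^{1/3}+o_1(1)\big\}.
\end{equation}

For $\rho>0$ and $t\ge0$, let $T(\rho,t)$ be the unique positive root of $\sigma^2/T-tT^{1/3}=\rho$. The derivative of the left side is at most $-\sigma^2/T^2$. So $T$ is smooth, and \eqref{a:alg} gives $\tau_k=T(\rho_k,t_k)+o_1(1)$. Thus \eqref{a:step} is a perturbed Euler scheme for
\begin{equation}\label{a:ode}
\rho'(t)=-\tfrac32\,T(\rho(t),t)^{1/3},\qquad\rho(0)=\sigma .
\end{equation}
The function $\varrho$ solves \eqref{a:ode} on $[0,\kappa_c)$. To see this, write $\tau=\tau(t)$, so that $t=\tau^{2/3}-\sigma^2\tau^{-4/3}$ and $\varrho=2\sigma^2/\tau-\tau$. Then $\sigma^2/\tau-t\tau^{1/3}=\varrho$, that is, $T(\varrho(t),t)=\tau(t)$. Moreover,
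\[
\frac{d\varrho}{d\tau}=-\Big(1+\frac{2\sigma^2}{\tau^2}\Big),\qquad
\frac{dt}{d\tau}=\frac23\tau^{-1/3}\Big(1+\frac{2\sigma^2}{\tau^2}\Big),
\]
and the ratio of these derivatives is $-\frac32\tau^{1/3}$.

Take $\rho_*=\varrho(\kappa)/2$. Let $k_*$ be the first $k$ with $\rho_k<\rho_*$, or $d$ if there is none. For $k\le k_*$, the preceding relations and \eqref{a:comp} give
\[
|\rho_k-\varrho(t_k)|\le|\rho_0-\sigma|+Cn^{-2/3}\sum_{l<k}|\rho_l-\varrho(t_l)|+o_p(1),
\]
where the last term does not depend on $k$. Here $\rho_0=\|\eps-\bar\eps\one\|/\sqrt n\to^p\sigma$. By the discrete Gronwall inequality, $\max_{k\le k_*}|\rho_k-\varrho(t_k)|\to^p0$. Hence, with probability tending to one, $\rho_{k_*}>\rho_*$ and $k_*=d$. So $\rho_d\to^p\varrho(\kappa)$, and \eqref{a:alg} gives $\tau_d\to^p\tau(\kappa)$. \qed

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{t:main}]
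By Proposition \ref{p:ode}, \eqref{a:mono} and \eqref{e:sand}, with probability tending to one all components of all $[d]$-solutions have oscillation less than $2L$. Suppose a minimizer in \eqref{e:lse} violated the oscillation bound. A convex combination of it with a $[d]$-solution would then be a $[d]$-solution with largest oscillation exactly $2L$, which is impossible.

Hence $Y-\hat Y=r^{[d]}$ and $\hat f_j=g_j-\bar f_j$ for a $[d]$-solution $(g_j)$, where $\bar f_j=n^{-1}\sum_if_j(X_{ij})\prec n^{-1/2}$. Part (b) follows from \eqref{e:sand}.

The first limit in (c) follows from \eqref{a:emp}, \eqref{e:gain}, \eqref{a:mean}, \eqref{a:stab} and Proposition \ref{p:ode}. The third is part of Proposition \ref{p:ode}. That proposition also gives
\begin{equation}\label{a:gam}
\gamma_{[d]}\to^p\varrho(\kappa)/\tau=2\sigma^2/\tau^2-1 .
\end{equation}
Therefore
\begin{equation}\label{a:ins}
\frac{\|\eps-r^{[d]}\|^2}n=\frac{\|\eps\|^2}n-2\sigma^2\gamma_{[d]}+\rho_{[d]}^2\to^p\tau^2-\sigma^2,
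\end{equation}
which is the second limit.

For (a), let $J_l=[d]\setminus\{j_l\}$, $J_0=[d]\setminus\{j_1,\dots,j_p\}$ and $\xi_l=r^{J_l}/\gamma_{J_l}$ for $0\le l\le p$. Removing the components one at a time, as for \eqref{a:stab}, gives $\|\xi_l-\xi_0\|^2=o_p(n)$ and $\|\xi_l\|^2/n\to^p\tau^2$. By Lemma \ref{l:fine}, $\|\xi_l\|_\infty\le n^{1/4}$ with probability tending to one.

Both $\xi_l$ and $\xi_0$ are independent of column $j_l$. By \eqref{e:sand} and Lemma \ref{l:uni}(a),(b), applied conditionally, $\hat f_{j_l}(x_l)$ is within $o_p(n^{-1/3})$ of the univariate fit to $f_{j_l}(X_{\cdot j_l})+\xi_0$ at $x_l$. Given $\xi_0$, these $p$ fits are independent, and Lemma \ref{l:uni}(a) gives their limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:or}]
Here $\kappa=0$ and $\tau=\sigma$. Let $J'=[d]\setminus\{j\}$ and $\xi=r^{J'}/\gamma_{J'}$. By \eqref{a:gam}, \eqref{a:ins} and $\|r^{[d]}-r^{J'}\|\le\|v_j\|$, we have $\|\xi-(\eps-\bar\eps\one)\|^2=o_p(n)$. As in the previous proof, $\hat f_j(x)=\tilde g(x)+o_p(n^{-1/3})$. Apply Lemma \ref{l:uni}(b) conditionally, with $\xi^\circ=\eps-\bar\eps\one$, and use $\bar\eps=O_p(n^{-1/2})$.
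\end{proof}

\begin{proof}[Proof of Theorem \ref{t:int}]
Fix $\kappa'\in(0,\kappa_c)$ and choose $k\le d$ with $t_k\to\kappa'$. In \eqref{e:lse}, use a $[k]$-solution for the first $k$ components and $f_j+\beta_j-\int\beta_j$ for the others. This gives
\[
\sqrt{\RSS/n}\le\rho_{[k]}+n^{-1/2}\Big\|\sum_{j>k}\Big\{\beta_j(X_{\cdot j})-\one\int\beta_j\Big\}\Big\| .
\]
The last term has mean square at most $2L^2db^3=o(1)$. By Proposition \ref{p:ode}, $\rho_{[k]}\to^p\varrho(\kappa')$. Now let $\kappa'\uparrow\kappa_c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:var}]
Given the design, $R(\eps)=Y-\hat Y$ is $1$-Lipschitz, and its divergence equals $n-\mathrm{df}$ almost everywhere \cite{mw}. The second-order Stein identity \cite{bz} states that
\[
E\big(\ip{R}{\eps}-\sigma^2\,\mathrm{div}R\big)^2=\sigma^2E\|R\|^2+\sigma^4E\,\mathrm{tr}\{(\nabla R)^2\}.
\]
The right side is $O(n)$, because $\|R\|\le\|\eps\|+\|k_{[d]}\|$. Hence $1-\mathrm{df}/n=\gamma_{[d]}+o_p(1)$. All three claims now follow from \eqref{a:gam} and Theorem \ref{t:main}(c).
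\end{proof}

\end{document}
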